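# Seiberg–Witten theory for edge-cone metrics of arbitrary angle: a proof of LeBrun's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** LeBrun found Seiberg–Witten obstructions to Einstein metrics on 4-manifolds with cone angle $2\pi/p$ along a surface, for $p$ an integer. He conjectured that they extend to more general angles. We prove the obstructions and the underlying sharp curvature estimates, with their equality cases, for every angle in $(0,2\pi]$. We also show that the scalar curvature estimate fails for every angle greater than $2\pi$.

## 1. Introduction

Throughout, $M$ is a closed connected oriented smooth 4-manifold and $\Sigma\subset M$ is a nonempty closed oriented embedded surface. Following Atiyah and LeBrun [AL], an *edge-cone metric of angle* $2\pi\beta$ on $(M,\Sigma)$ is a smooth metric on $M\setminus\Sigma$ which, in suitable transverse polar coordinates near each point of $\Sigma$, has the form
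$$g=d\rho^2+\beta^2\rho^2\big(d\theta+u_j(z)dz^j\big)^2+w_{jk}(z)\,dz^jdz^k+\rho^{1+\varepsilon}h .$$
Here $\varepsilon>0$, and the Cartesian components of $h$ have continuous derivatives of all orders with respect to $\rho\partial_\rho$, $\partial_\theta$ and $\partial_{z^j}$.

### Previous results

Put $\chi_\beta=\chi(M)-(1-\beta)\chi(\Sigma)$ and $\tau_\beta=\tau(M)-\frac13(1-\beta^2)[\Sigma]^2$. By [AL, §2], every edge-cone metric has square-integrable curvature and satisfies
$$2\chi_\beta\pm3\tau_\beta=\frac1{4\pi^2}\int_M\Big(\frac{s^2}{24}+2|W_\pm|^2-\frac{|\mathring r|^2}2\Big)d\mu .\tag{1}$$
This gives a Hitchin–Thorpe obstruction to Einstein metrics, which depends only on the homeomorphism type of $(M,\Sigma)$.

LeBrun [L4] obtained stronger obstructions in the following setting.

> **(S)** $(X,\omega_0)$ is a closed symplectic 4-manifold and $\Sigma\subset X$ is a symplectic surface. The class $c_\beta=c_1(X)-(1-\beta)[\Sigma]$ satisfies $c_\beta\cdot[\omega_0]<0$. The manifold $M=X\#\ell\overline{\mathbb{CP}}{}^2$ is the blow-up of $X$ at $\ell\ge0$ points of $X\setminus\Sigma$.

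For $\beta=1/p$, he proved Theorem A below for metrics of orbifold regularity, and deduced Theorem B. He conjectured that such results hold for more general angles. He also noted that the estimates for general edge-cone metrics were open even when $\beta=1/p$. I know of no later extension of his theorems.

### New results

**Theorem A.** *Assume (S), with any real $\beta\in(0,1]$. Every edge-cone metric of angle $2\pi\beta$ on $(M,\Sigma)$ satisfies*
$$\int_M s^2\,d\mu\ge32\pi^2c_\beta^2,\qquad \int_M\big(s-\sqrt6|W_+|\big)^2d\mu\ge72\pi^2c_\beta^2 .$$
*Equality holds in either estimate if and only if $\ell=0$ and the metric is Kähler–Einstein on $M\setminus\Sigma$, compatibly with the orientation, with $s<0$.*

**Theorem B.** *Assume (S), with any real $\beta\in(0,1]$. If $\ell\ge\frac13c_\beta^2$, then $(M,\Sigma)$ has no Einstein edge-cone metric of angle $2\pi\beta$.*

Both follow from Theorem 4, which needs no symplectic hypothesis and, for $\beta<1$, allows much weaker asymptotics. We also obtain a Miyaoka–Yau inequality, and dependence on the smooth structure over an interval of angles.

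**Corollary C.** *Assume (S), with $\ell=0$ and $\beta\in(0,1]$. If $(M,\Sigma)$ has an Einstein edge-cone metric of angle $2\pi\beta$, then $\chi_\beta\ge3\tau_\beta$. If equality holds, every such metric is locally complex hyperbolic, up to scale, on $M\setminus\Sigma$.*

**Corollary D.** *There are homeomorphic pairs $(M_1,\Sigma_1)$ and $(M_2,\Sigma_2)$ such that the first has Einstein edge-cone metrics for all $\beta\in(0,\frac13)$, while the second has none for any $\beta\in(0,1]$.*

The range of angles in Theorem A is optimal.

**Theorem E.** *Let $\beta>1$. Every pair $(M,\Sigma)$ has an edge-cone metric of angle $2\pi\beta$ with positive scalar curvature. Moreover, the infimum of $\int s^2d\mu$ over edge-cone metrics of this angle is zero.*

For instance, let $X$ be a product of two curves of genus greater than $(\beta+1)/2$, and let $\Sigma$ be a factor. Then (S) holds and $c_\beta^2>0$, so the first estimate of Theorem A fails. Li and Mantoulidis [LM, §8] gave particular examples in which angles above $2\pi$ evade scalar curvature obstructions. Theorem E treats every pair and every such angle. We make no claim about Einstein metrics with $\beta>1$.

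### Method

The key idea comes from Di Cerbo's work on Poincaré cusps [D], which builds on Biquard [Bi] and Rollin [R]. One caps off the metric near $\Sigma$ and perturbs the Seiberg–Witten equations by a form dual to $\Sigma$. The large positive scalar curvature of the cap then absorbs the perturbation in the Lichnerowicz formula.

The perturbation need not be integral, so this idea can reach all real angles. We add two ingredients. The first is a smoothing whose errors are pointwise small compared with the curvature of the cap. The second is a further cancellation, which absorbs the Weyl curvature of the cap. The integral estimates and their equality cases adapt LeBrun's arguments for smooth metrics [L1, L2, L3].

## 2. Preliminaries

### Conical metrics

Identify a neighbourhood of $\Sigma$ with a disc bundle in a Hermitian line bundle. Let $\rho$ be the fibre norm, $\eta$ a connection form equal to $d\theta$ on the fibres, and $g_\Sigma$ a metric on $\Sigma$. Put
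$$\bar g=d\rho^2+\beta^2\rho^2\eta^2+g_\Sigma .$$
Call a smooth metric $g$ on $M\setminus\Sigma$ *conical of angle* $2\pi\beta$ if, for some such $\bar g$, in smooth coordinates on $M$,
$$\rho^k|\partial^k(g-\bar g)|\to0\quad\text{uniformly as }\rho\to0,\qquad k=0,1,2.\tag{2}$$

Edge-cone metrics are conical. Indeed, their tangent cones determine a metric $g_\Sigma$, a normal subbundle of $TM|_\Sigma$ and a norm on it. Choose a tubular neighbourhood adapted to these data. Its coordinates differ from the given local ones by $O(\rho^2)$, so the quantities in (2) are $O(\rho)$. Likewise, smooth metrics are conical with $\beta=1$. Every conical metric is uniformly equivalent to a smooth one.

### Self-dual parts of cohomology classes

For $a\in H^2(M;\mathbb R)$, let $\mathcal A(a)$ be the $L^2$-closure of the set of smooth closed forms representing $a$. By continuity, $\int\alpha\wedge\alpha'=a\cdot a'$ for $\alpha\in\mathcal A(a)$ and $\alpha'\in\mathcal A(a')$. In particular these affine spaces are disjoint.

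For a conical metric $g$, let $\hat a\in\mathcal A(a)$ be the element of least $L^2(g)$-norm. It depends linearly on $a$, and $\|a\|_g:=\|\hat a\|_{L^2(g)}$ is a Euclidean norm.

Write $g_j\rightsquigarrow g$ if the $g_j$ are smooth metrics on $M$, equivalent to $g$ with constants independent of $j$, and eventually equal to $g$ on each compact subset of $M\setminus\Sigma$. Such sequences exist by a cutoff.

**Lemma 1.** *If $g_j\rightsquigarrow g$, then $\|a\|_{g_j}\to\|a\|_g$.*

*Proof.* Dominated convergence applied to $\hat a$ gives $\limsup\|a\|_{g_j}\le\|a\|_g$. So the $g_j$-harmonic representatives are bounded in $L^2$, and their weak limits lie in $\mathcal A(a)$. Lower semicontinuity on compact subsets of $M\setminus\Sigma$ gives $\liminf\|a\|_{g_j}\ge\|a\|_g$. ∎

Define $*_g$ on $H^2$ by $\langle a,a'\rangle_g=a\cdot *_ga'$. By Lemma 1 it is the limit of the Hodge stars $*_{g_j}$, so it is an involution. Put $a^\pm=\frac12(a\pm *_ga)$. The intersection form is positive definite on the $(+1)$-eigenspace and negative definite on the $(-1)$-eigenspace. For $\alpha\in\mathcal A(a)$,
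$$\|\alpha^+\|_{L^2}^2=\tfrac12\big(\|\alpha\|_{L^2}^2+a^2\big)\ \ge\ \tfrac12\big(\|a\|_g^2+a^2\big)=(a^+)^2,\tag{3}$$
with equality exactly when $\alpha=\hat a$.

### The Seiberg–Witten equations

In this subsection the metric is smooth, and $\Delta=d^*d$. Let $\mathfrak s$ be a spin$^c$ structure, $A$ a connection on its determinant line, and $\Phi$ a positive spinor. Let $\psi$ be the usual real self-dual form quadratic in $\Phi$, normalized so that
$$x:=|\psi|=|\Phi|^2 .$$
Given a closed real 2-form $\Omega$ and a smooth function $f>0$, consider
$$D_A\Phi=0,\qquad \alpha^+=-\frac{f\psi}{2\sqrt2},\qquad\text{where }\alpha=iF_A+\Omega .\tag{4}$$
Thus $[\alpha]=2\pi c_1(\mathfrak s)+[\Omega]$. We use three standard facts.

*Existence.* If $b^+>1$ and the Seiberg–Witten invariant of $\mathfrak s$ is nonzero, then (4) has a smooth solution. If $b^+=1$, there is an invariant for each *chamber*, that is, each component of $\{a:a^2>0\}$. There is then a solution whenever $[\alpha]^+$ lies in a chamber with nonzero invariant. See [M] for $f=1$. The general case follows by using the metric $f^{-2}g$, as in [L2].

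*Taubes's theorem* [T]. On a symplectic manifold $(M,\omega)$, the canonical spin$^c$ structure, with $c_1(\mathfrak s)=c_1(M,\omega)$, has invariant $\pm1$. When $b^+=1$ this refers to the chamber containing $-[\omega]$. When $b^+>1$ one also has $c_1\cdot[\omega]\le0$.

*Weitzenböck formulas.* Solutions of (4) satisfy
$$0=2\Delta x+4|\nabla_A\Phi|^2+sx+2\sqrt2\langle\Omega,\psi\rangle+fx^2 .\tag{5}$$
On self-dual forms,
$$(d+d^*)^2=\nabla^*\nabla-2W_++\tfrac s3 .\tag{6}$$

The derivative of $\Phi\mapsto\psi$ kills $i\Phi$ and multiplies lengths by $2|\Phi|$ on its orthogonal complement. Hence
$$4x|\nabla_A\Phi|^2=|\nabla\psi|^2+4|\xi|^2,\qquad \xi:=\operatorname{Re}\langle\nabla_A\Phi,i\Phi\rangle .$$
Multiply (5) by $x$, integrate, and use (6). This gives
$$\int_M\big(\mathcal D+\mathcal P+fx^3\big)d\mu=0,\tag{7}$$
where
$$\mathcal D=2|dx|^2+4|\xi|^2+2|d\psi|^2,\qquad \mathcal P=\tfrac23sx^2+2W_+(\psi,\psi)+2\sqrt2\langle\Omega,\psi\rangle x .$$

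## 3. Opening the cone

Let $g$ be conical of angle $2\pi\beta$, and let $\beta'>\beta$. Define
$$b(t)=-\big(1-(\beta/\beta')^2\big)e^{-t^2/(1-t^2)}\quad(0\le t<1),\qquad b(t)=0\quad(t\ge1).$$
Put $N=\sqrt{1+b}$. The surface metric $\gamma=N(\rho)^2d\rho^2+\beta^2\rho^2d\theta^2$ has angle $2\pi\beta'$ at the origin. Its Gauss curvature vanishes for $\rho\ge1$, and for $\rho<1$ it is
$$K=\frac{N'}{\rho N^3}=\frac{|b|}{(1-\rho^2)^2N^4}.$$
In particular
$$|b|+|b'|\le3K\ \text{ everywhere},\qquad K\ge k_0>0\ \text{ on }[0,\tfrac12].\tag{8}$$

Fix a smooth function $0\le\zeta\le1$ equal to $0$ on $[0,\frac14]$ and to $1$ on $[\frac12,\infty)$. For small $r>0$ set
$$g_r=\bar g+b(\rho/r)\,d\rho^2+\zeta(\rho/r)(g-\bar g),\qquad K_r=r^{-2}K(\rho/r).$$
Then $g_r=g$ outside $\{\rho<r\}$, and $g_r$ is equivalent to $g$ uniformly in $r$.

Near $\Sigma$, the radial arclength $\int_0^\rho N(t/r)dt$ is $\rho$ times a smooth positive function of $\rho^2$. Using it as the radial coordinate shows that $g_r$ is an edge-cone metric of angle $2\pi\beta'$. It is smooth if $\beta'=1$.

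Let $\mathbf 1_r$ be the indicator function of $M\setminus\{\rho<r/2\}$. On the tube, let $e_r$ be the $g_r$-unit self-dual form in the direction of $(\rho\,d\rho\wedge\eta)^+$.

**Lemma 2.** *There are numbers $\delta_r\to0$ such that, pointwise,*
$$|s(g_r)-\mathbf 1_r\,s(g)-2K_r|\le\delta_rK_r,\tag{9}$$
$$\big|W_+(g_r)-K_r\big(\tfrac12e_r\otimes e_r-\tfrac16I\big)\big|_{g_r}\le\mathbf 1_r|W_+(g)|_g+\delta_rK_r.\tag{10}$$

*Proof.* Take normal coordinates $z$ for $g_\Sigma$ at a point of $\Sigma$, trivialize the line bundle, and magnify coordinates and lengths by $1/r$. On $\{\rho\le1,|z|\le1\}$ the rescaled metric $g_r$ is
$$G_0+B+\mathcal E,\qquad G_0=d\rho^2+\beta^2\rho^2d\theta^2+|dz|^2,\qquad B=b(\rho)d\rho^2 .$$
The error $\mathcal E$ has two sources. The terms coming from $\eta$ and $g_\Sigma$ are $O(r)$. The term $\zeta\cdot(g-\bar g)$ is supported in $\rho\ge\frac14$ and is controlled by (2).

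On sectors, use the coordinates $(\rho e^{i\beta'\theta},z)$. Both $\gamma$ and $\rho^2d\theta$ are smooth up to $\rho=0$ in these coordinates. So $\mathcal E\to0$ in $C^2$, uniformly in the base point. Below, $o(1)$ denotes a quantity bounded by $C(\beta,\beta')\|\mathcal E\|_{C^2}$.

The product metric $G_0+B=\gamma+|dz|^2$ has curvature tensor $K\nu\otimes\nu$, where $\nu$ is the area form of $\gamma$. It therefore has $s=2K$ and $W_+=K(\frac12e\otimes e-\frac16I)$, where $e=\sqrt2\,\nu^+=e_r+o(1)$. Adding $\mathcal E$ changes these by $o(1)$. On $\rho<\frac12$ this is $o(1)K$ by (8), which proves the lemma there.

Now let $\frac12\le\rho\le1$. Here $g=G_0+\mathcal E$. In coordinates, the covariant curvature tensor of a metric $G$ has the form
$$R(G)=L(\partial^2G)+Q(G,\partial G),$$
where $L$ is linear with constant coefficients and $Q$ is smooth. The term $L$ cancels in a mixed second difference. Hence, pointwise,
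$$\big|R(G_0+B+\mathcal E)-R(G_0+\mathcal E)-R(G_0+B)+R(G_0)\big|\le C\|\mathcal E\|_{C^1}(|b|+|b'|).$$
Since $G_0$ is flat, (8) gives
$$R(g_r)=R(g)+K\nu\otimes\nu+o(1)K .$$

Take the scalar and self-dual Weyl components with respect to $g_r$. For the term $R(g)=o(1)$, using $g$ instead of $g_r$ costs $o(1)|b|\le o(1)K$. For the term $K\nu\otimes\nu$, using $G_0+B$ instead of $g_r$ costs $o(1)K$. Scaling back gives (9) and (10). ∎

## 4. The two cancellations

In this section and the next, $g$ is either conical with $0<\beta<1$ or an edge-cone metric with $\beta=1$. Put
$$U=\max(-s,0),\qquad V=\tfrac23\max\big(\sqrt6|W_+|-s,\,0\big).$$
A trace-free symmetric endomorphism $W$ of $\Lambda^+$ satisfies
$$2W(\psi,\psi)\ge-\tfrac23\sqrt6\,|W||\psi|^2 .\tag{11}$$

**Proposition 3.** *Let $|t|\le1-\beta$. There are metrics $g_j\rightsquigarrow g$, smooth closed 2-forms $\Omega_j$, and bounded upper semicontinuous functions $U_j,V_j\ge0$ on $M$ with the following properties.*

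1. *$[\Omega_j]\to2\pi t[\Sigma]$.*
2. *On each compact subset of $M\setminus\Sigma$, eventually $\Omega_j=0$, $U_j=U$ and $V_j=V$.*
3. *$U_j\to U$ in $L^2$ if $U\in L^2$, and $V_j\to V$ in $L^2$ if $V\in L^2$.*
4. *With respect to $(g_j,\Omega_j)$, every self-dual form $\psi$ of length $x$ satisfies*
$$sx+2\sqrt2\langle\Omega_j,\psi\rangle\ge-U_jx,\qquad \mathcal P\ge-V_jx^2 .\tag{12}$$

*Proof.* Suppose $\beta<1$, and use §3 with $\beta'=1$. Let $\lambda=\beta/N(\rho/r)-\beta$ and
$$\Theta_r=-d(\lambda\eta)=K_r\,\beta N(\rho/r)\,\rho\,d\rho\wedge\eta-\lambda\,d\eta .$$
This is a smooth closed form supported in the tube. Its fibre integral is $2\pi\lambda(0)=2\pi(1-\beta)$, so $[\Theta_r]=2\pi(1-\beta)[\Sigma]$.

The decomposable form $\beta N\rho\,d\rho\wedge\eta$ has length $1+o(1)$. The form $d\eta$ is bounded, and $|\lambda|\le C|b(\rho/r)|\le C'r^2K_r$. After enlarging $\delta_r\to0$, we therefore have
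$$\big|\Theta_r^+-K_re_r/\sqrt2\big|\le\delta_rK_r .\tag{13}$$

Take $r=r_j\to0$ with $6\delta_r<1$, and put
$$g_j=g_r,\quad q=\frac{(1-6\delta_r)\,t}{1-\beta},\quad \Omega_j=q\Theta_r,\quad U_j=\mathbf 1_rU,\quad V_j=\mathbf 1_rV .$$
Properties 1–3 are immediate. Let $p=\langle e_r,\psi\rangle$, so that $|p|\le x$. By (9), (13) and $|q|\le1-6\delta_r$,
$$sx+2\sqrt2\langle\Omega_j,\psi\rangle\ge-U_jx+K_r\,(2x+2qp-4\delta_rx)\ge-U_jx .$$
This is the cancellation used in [D]. Next, (9), (10), (11) and (13) give
$$\begin{aligned}\mathcal P&\ge-V_jx^2+K_r\big(\tfrac43x^2+p^2-\tfrac13x^2+2qpx-6\delta_rx^2\big)\\&=-V_jx^2+K_r\big((p+qx)^2+(1-q^2-6\delta_r)x^2\big)\ \ge\ -V_jx^2 .\end{aligned}$$
This is the second cancellation.

If $\beta=1$, then $g$ is $C^1$ with second derivatives $O(1+\rho^{\varepsilon-1})$, so $g\in C^1\cap W^{2,2}$. Mollifying in shrinking tubes gives $g_j\rightsquigarrow g$ with convergence in $C^1\cap W^{2,2}$. The curvatures then converge in $L^2$. Take $\Omega_j=0$, $U_j=U(g_j)$ and $V_j=V(g_j)$. ∎

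## 5. The main estimate

Call a class $a=c_1(\mathfrak s)+t[\Sigma]$ *basic for $g$* if $|t|\le1-\beta$, $a^+\ne0$, and $\mathfrak s$ has nonzero Seiberg–Witten invariant. When $b^+=1$, the invariant is taken in the chamber of $a^+$.

**Theorem 4.** *If $a$ is basic for $g$, then*
$$\int_MU^2d\mu\ge32\pi^2(a^+)^2,\qquad\int_MV^2d\mu\ge32\pi^2(a^+)^2 .$$
*Equality in the first estimate implies equality in the second. Equality in the second implies the following.*

(i) *$V$ is a positive constant, and $M\setminus\Sigma$ carries a closed self-dual form $e$ of unit length with $W_+(e,e)=-\sqrt{2/3}\,|W_+|$.*

(ii) *If $a'$ is basic for $g$ and $a'^+=a^+$, then $a'=a$.*

*Proof.* Take the data of Proposition 3, and put $a_j=c_1(\mathfrak s)+[\Omega_j]/2\pi$. Quantities indexed by $j$ are computed with $g_j$. By Lemma 1, $a_j^+\to a^+$. So for large $j$ and any smooth $f_j>0$, equation (4) has a solution $(A_j,\Phi_j)$ for the data $(g_j,\Omega_j,f_j)$. By (3),
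$$\int f_j^2x_j^2=8\|\alpha_j^+\|^2_{L^2}\ge32\pi^2(a_j^+)^2 .\tag{14}$$
In each estimate we may assume that the left side is finite.

**The first estimate.** Take $f_j=1$. Integrating (5) and using (12) gives $\int(4|\nabla\Phi_j|^2+x_j^2)\le\int U_jx_j$. Equivalently,
$$\int U_j^2\ge\int x_j^2+\int(U_j-x_j)^2+8\int|\nabla\Phi_j|^2 .\tag{15}$$
Now use (14) and let $j\to\infty$.

**The second estimate.** By upper semicontinuity, we can choose smooth $f_j>0$ with $f_j^2\ge V_j$ and $f_j\to\sqrt V$ in $L^4$. Combining (7) with the identity
$$f^4=f^2x^2+f(f-x)^2(f+2x)+2(f^2x^2-fx^3)$$
gives
$$\int f_j^4=\int f_j^2x_j^2+\int f_j(f_j-x_j)^2(f_j+2x_j)+2\int\mathcal D_j+2\int(\mathcal P_j+f_j^2x_j^2).\tag{16}$$
The last three integrands are nonnegative, the last one by (12). Again use (14) and let $j\to\infty$.

**Limits of solutions.** Suppose that $\int f_j^2x_j^2$ is bounded, and that on each compact subset of $M\setminus\Sigma$ the function $f_j$ eventually equals a fixed positive constant. By (3), $\alpha_j$ is bounded in $L^2(M)$.

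On a ball with compact closure in $M\setminus\Sigma$, the equations are eventually the unperturbed Seiberg–Witten equations for $g$, up to a constant scaling of $\Phi$. There $x_j$ is bounded in $L^2$ and $(2\Delta+s)x_j\le0$, so $x_j$ is locally uniformly bounded. Also $F_{A_j}$ is bounded in $L^2$. Coulomb gauge fixing and the usual elliptic bootstrap give a subsequence converging smoothly on smaller balls, modulo gauge.

The forms $\psi_j$ and $\alpha_j$ are gauge invariant. A diagonal subsequence of them therefore converges smoothly on compact subsets of $M\setminus\Sigma$, say to $\psi$ and $\alpha$. The convergence $\alpha_j\to\alpha$ is also weak in $L^2(M)$. Since $a_j\to a$, we have $\alpha\in\mathcal A(2\pi a)$.

**Equality in the first estimate.** By (15), the local limits satisfy $\nabla_A\Phi=0$ and $|\Phi|^2=U$. Since $U\not\equiv0$ and $M\setminus\Sigma$ is connected, $s$ is a negative constant and $\psi$ is parallel and nonzero. So $g$ is Kähler, which gives $\sqrt6|W_+|=|s|/2$. Hence $V=U$.

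**Equality in the second estimate.** The last three integrals in (16) now tend to zero. In particular $\int|dx_j|^2\to0$. The metrics are uniformly equivalent, so the Poincaré inequality gives constants $\kappa_j\ge0$ with $x_j-\kappa_j\to0$ in $L^2$.

Pass to a subsequence with $\kappa_j\to\kappa\in[0,\infty]$ and such that, almost everywhere,
$$x_j\to\kappa,\qquad f_j\to\sqrt V,\qquad f_j(f_j-x_j)^2(f_j+2x_j)\to0 .$$
Then $V=\kappa^2$ almost everywhere on $\{V>0\}$. But $V$ is continuous and not identically zero on the connected set $M\setminus\Sigma$. Hence $V\equiv\kappa^2$ with $0<\kappa<\infty$.

Using cutoffs and property 2, choose the $f_j$ again so that they also equal $\kappa$ on an exhaustion of $M\setminus\Sigma$. Solve (4) again and pass to a limit as above. By (16), the limit satisfies
$$x=\kappa,\qquad\xi=0,\qquad d\psi=0,\qquad\mathcal P=-Vx^2 .$$
This proves (i), with $e=\psi/\kappa$.

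Moreover $\alpha^+=-Ve/2\sqrt2$, so $\|\alpha^+\|^2_{L^2}=\frac18\int V^2=4\pi^2(a^+)^2$. By (3), $\alpha=2\pi\hat a$.

For (ii), run the same construction for $a'$, obtaining $e'$ and $\alpha'=2\pi\hat a'$. Since $(a-a')^+=0$, (3) gives $(\alpha-\alpha')^+=0$. Hence $e=e'$.

On a ball the two spin$^c$ structures are isomorphic. The two limiting spinors are nowhere zero and have the same $\psi$, so they agree after a gauge transformation. The conditions $\xi=\xi'=0$ then force the two connections to agree. Thus $\alpha=\alpha'$ on $M\setminus\Sigma$, and so $a=a'$. ∎

## 6. Proofs of A–D

Assume (S) and write $c=c_\beta$. The adjunction formula $c_1(X)\cdot[\Sigma]=\chi(\Sigma)+[\Sigma]^2$ gives
$$2\chi_\beta+3\tau_\beta=c^2-\ell .\tag{17}$$

**Proof of Theorem A.** If $c^2<0$, both estimates hold strictly. So assume $c^2\ge0$. Since $c\ne0$, (3) gives $(c^+)^2>0$.

Let $E_1,\dots,E_\ell$ be the exceptional classes. Each reflection $E_i\mapsto-E_i$ is induced by an orientation-preserving diffeomorphism of $M$ acting trivially on $H^2(X)$. Apply Taubes's theorem to a symplectic blow-up and then use these diffeomorphisms. For all signs $\epsilon_i$, we obtain a spin$^c$ structure with Chern class $c_1(X)+\sum\epsilon_iE_i$ and nonzero invariant. If $b^+=1$, the relevant chamber is that of $-[\omega_0]$.

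Choose signs with $\epsilon_iE_i\cdot c^+\ge0$, and let $a=c+\sum\epsilon_iE_i$. Then
$$a^+\cdot c^+\ge(c^+)^2>0 .\tag{18}$$
If $b^+=1$, then $c$ lies in the closure of the chamber of $-[\omega_0]$, because $c^2\ge0$ and $c\cdot[\omega_0]<0$. Since $c\cdot c^+>0$ and $a^+\cdot c^+>0$, both $c^+$ and $a^+$ lie in that chamber. So in all cases $a$ is basic for $g$, with $t=\beta-1$.

By (18) and Cauchy–Schwarz, $(a^+)^2\ge(c^+)^2\ge c^2$. Theorem 4 now gives both estimates.

Suppose equality holds in one of them. Then $c=c^+$, so $E_i\cdot c^+=0$ and every choice of signs is allowed. For each choice, equality holds in Theorem 4, and $a^+=c$ by (18) and equality in Cauchy–Schwarz. By (ii), these $2^\ell$ classes coincide. Hence $\ell=0$.

Take $e$ from (i), and put $w=W_+(e,e)\le0$ and $n=|\nabla e|^2$. Then $|W_+|^2=\frac32w^2$. Pairing (6) with $e$ gives $s=6w-3n$, and so $V=-\frac23s-2w=2n-6w$. Therefore
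$$\frac{s^2}{24}+2|W_+|^2-\frac{V^2}8=\frac32wn-\frac{n^2}8 .$$
Since $\frac18\int V^2=4\pi^2c^2$, equations (1) and (17) give
$$\int_M\Big(\frac32wn-\frac{n^2}8-\frac{|\mathring r|^2}2\Big)d\mu=0 .$$
Each term is nonpositive, so $\nabla e=0$ and $\mathring r=0$. Thus $g$ is Kähler–Einstein, with $s=-V<0$.

Conversely, such a metric has $\sqrt6|W_+|=-s/2$. When $\ell=0$, (1) and (17) then give equality in both estimates. ∎

**Proof of Theorem B.** Suppose $g$ is Einstein. By (1), (17), Cauchy–Schwarz and Theorem A,
$$c^2-\ell=\frac1{4\pi^2}\int\Big(\frac{s^2}{24}+2|W_+|^2\Big)\ge\frac1{4\pi^2\cdot27}\int\big(s-\sqrt6|W_+|\big)^2\ge\frac23c^2 .$$
So $\ell\le c^2/3$. If $\ell=c^2/3$, the equality case of Theorem A gives $\ell=0$ and $s<0$. Then $c^2-\ell=0$ while the first integral is positive, a contradiction. ∎

**Proof of Corollary C.** By (1), (17) and Theorem A,
$$2\chi_\beta-3\tau_\beta=\frac1{4\pi^2}\int\Big(\frac{s^2}{24}+2|W_-|^2\Big)\ge\frac{c^2}3=\frac13(2\chi_\beta+3\tau_\beta).$$
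This says $\chi_\beta\ge3\tau_\beta$. In the case of equality, $g$ is Kähler–Einstein with $s<0$ and $W_-=0$. It therefore has constant negative holomorphic sectional curvature. ∎

**Proof of Corollary D.** We use two standard genus-2 Lefschetz fibrations over $S^2$ [GS, Chapters 7–8; Ma].

- The surface $Z=\mathbb{CP}^2\#13\overline{\mathbb{CP}}{}^2$ has one whose vanishing cycles normally generate the fundamental group of the fibre. Here $(\chi,\tau)=(16,-12)$.
- The surface $Y=(T^2\times S^2)\#4\overline{\mathbb{CP}}{}^2$ has Matsumoto's fibration. Here $(\chi,\tau)=(4,-4)$.

Let $M_1$ be the double cover $\pi:M_1\to\mathbb{CP}^1\times\mathbb{CP}^1$ branched along a smooth curve of bidegree $(6,6)$. It is the fibre sum of three copies of $Z$, and has $(\chi,\tau)=(56,-36)$. Let $\Sigma_1$ be a smooth fibre.

The class $K_{M_1}+(1-\beta)\Sigma_1$ is the pull-back of the class of bidegree $(1,2-\beta)$, so it is Kähler. By [JMR, Theorem 2], there is a Kähler–Einstein edge metric of angle $2\pi\beta$ for every $\beta\in(0,1]$. For $\beta<\frac13$ it is an edge-cone metric in the present sense [AL, §1].

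Let $X$ be a fibre sum of $Z$ and four copies of $Y$, and let $\Sigma_2$ be a regular fibre. Then $X$ is symplectic with $\Sigma_2$ symplectic [GS, §10.2], and $(\chi,\tau)(X)=(48,-28)$. Both $X\setminus\Sigma_2$ and $M_1\setminus\Sigma_1$ are Lefschetz fibrations over a disc containing the vanishing cycles of $Z$, so they are simply connected.

Thus $b^+(X)=9$, and Taubes's theorem gives $c_\beta\cdot[\omega_0]<0$ for $\beta<1$. For $\beta=1$ the same holds: $c_1(X)^2=12$, and equality in Taubes's inequality forces $c_1$ to be torsion [T]. Also
$$c_\beta^2=12+4(1-\beta)<24 .$$
By Theorem B, $M_2=X\#8\overline{\mathbb{CP}}{}^2$ has no Einstein edge-cone metric along $\Sigma_2$ for any $\beta\in(0,1]$.

Both $M_i$ are simply connected with intersection form $9\langle1\rangle\oplus45\langle-1\rangle$. Both classes $[\Sigma_i]$ have square zero. They are primitive because the complements are simply connected. They are not characteristic because $0\not\equiv-36\pmod 8$.

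By Wall [W], an isometry of the forms takes one class to the other. By Freedman [F], a homeomorphism realizes this isometry. Finally, homologous locally flat surfaces of equal genus with simply connected complements are equivalent by a homeomorphism [Bo, Theorem F]. ∎

## 7. Angles greater than $2\pi$: proof of Theorem E

Opening the angle from $2\pi$ to $2\pi\beta$ creates positive scalar curvature near $\Sigma$. We isotope $\Sigma$ so that this curvature appears wherever it is needed.

**Step 1: spreading out the surface.** Choose a chart $\mathbb R^4\subset M$ meeting $\Sigma$ in $\{y_1=y_2=0\}$, and let $Q=[1,2]\times[0,1]^3$. Every smooth function on $M$ that is negative somewhere is a scalar curvature [KW]. So there is a smooth metric $g$ with $s(g)\ge1$ outside $Q$.

For a large integer $m$, take a simple path along the edges of the lattice $\frac1m\mathbb Z^4$ as follows. It runs from the origin along the $y_1$-axis to a corner of $Q$, and then visits all lattice points of $Q$ row by row. Round its corners at scale $1/(10m)$.

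Push a finger of $\Sigma$ of radius $1/(100m)$ along this path. Take its circular cross-sections in the planes obtained from the $y_3y_4$-plane by normal parallel transport. The resulting surface $\Sigma_m$ is isotopic to $\Sigma$, so it suffices to treat $(M,\Sigma_m)$.

After magnification by $m$, the finger is assembled from translates of finitely many fixed pieces. Hence in $(M,m^2g)$ the surfaces $\Sigma_m$ have tubular radius bounded below, and the metric has uniformly bounded derivatives in Fermi coordinates.

Apply Lemma 2 to $(M,\Sigma_m,m^2g)$, opening the angle from $2\pi$ to $2\pi\beta$. The error $\mathcal E$ is $O(r)$ in $C^2$, uniformly in $m$. So a single $r$ gives $\delta_r\le1$ for all $m$.

Scaling back, we obtain edge-cone metrics $g_m$ of angle $2\pi\beta$, uniformly equivalent to $g$. Each has bounded scalar curvature. Let $T_m$ be the tube of radius $r/(2m)$ about $\Sigma_m$. By (8) and (9),
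$$s(g_m)\ge c\,m^2\ \text{ on }T_m,\qquad s(g_m)\ge s(g)\ \text{ elsewhere}.$$
Here and below, $c,c',C$ are positive constants independent of $m$.

**Step 2: positivity of the conformal Laplacian.** The cubes $P$ of side $1/m$ centred at the lattice points of $Q$ cover $Q$ and have disjoint interiors. The tube $T_m$ fills at least a fixed fraction of each. The Poincaré inequality therefore gives
$$\int_Pu^2\le C\Big(m^{-2}\int_P|du|^2+\int_{P\cap T_m}u^2\Big).$$
So, for the metric $g_m$,
$$\int_P(5|du|^2+su^2)\ge(c'm^2-C)\int_Pu^2 .$$
For large $m$ we also have $s\ge1$ outside these cubes. Fix $m$ so large that
$$\int_M(6|du|^2+su^2)\ge\int_M(|du|^2+u^2)\qquad\text{for all }u\in W^{1,2}(M).$$

Let $\mathcal L=6\Delta+s$. By Lax–Milgram, $\mathcal Lu=1$ has a weak solution. Testing against its negative part gives $u\ge0$. Off $\Sigma_m$ it is smooth, and it is positive there by the maximum principle.

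**Step 3: making the conformal factor constant near the edge.** Near $\Sigma_m$ the metric has the form $N^2d\rho^2+\rho^2\eta^2+g_{\Sigma_m}$, with $N$ a positive function of $\rho$. The function $\int_\rho^{\rho_0}N(t)\,dt/t$ is harmonic there and tends to $+\infty$ at $\Sigma_m$. Cut it off to a function $\Gamma\ge0$, smooth on $M\setminus\Sigma_m$.

Since $s>0$ near $\Sigma_m$, the function $\mathcal L\Gamma$ is bounded below. For small $\epsilon>0$, the positive function $v=u+\epsilon\Gamma$ therefore satisfies $\mathcal Lv>0$, and $v\to\infty$ at $\Sigma_m$.

Choose $T$ such that $s>0$ on $\{v\ge T\}$. Let $\phi$ be smooth, concave and nondecreasing, with $\phi(t)=t$ for $t\le T$ and $\phi$ constant for large $t$. Then
$$\mathcal L(\phi(v))=\phi'(v)\mathcal Lv-6\phi''(v)|dv|^2+s\big(\phi(v)-v\phi'(v)\big)>0 .$$
Indeed, all three terms are nonnegative. The first is positive where $\phi'(v)>0$, and the third is positive where $\phi'(v)=0$.

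Thus $g'=\phi(v)^2g_m$ has positive, bounded scalar curvature. The conformal factor is constant near $\Sigma_m$, so $g'$ is an edge-cone metric of angle $2\pi\beta$.

**Step 4: making $\int s^2$ small.** We use Lohkamp's theorem [Lo]. Let $\sigma\le s$ be a smooth function on a closed Riemannian manifold of dimension at least three, and let $\epsilon>0$. Then there is an arbitrarily $C^0$-close metric, unchanged outside the $\epsilon$-neighbourhood of $\{\sigma<s\}$, whose scalar curvature lies between $\sigma-\epsilon$ and $\sigma$.

Take $\sigma=\zeta_0\,s(g')$, where $0\le\zeta_0\le1$ equals $1$ near $\Sigma_m$ and is supported in a thin tube. To apply the theorem, temporarily smooth $g'$ in a much thinner tube, and restore it there afterwards.

The result is an edge-cone metric of angle $2\pi\beta$, $C^0$-close to $g'$. It has $|s|\le\epsilon$ outside the tube and $|s|\le\sup s(g')+\epsilon$ inside. As the tube shrinks and $\epsilon\to0$, we get $\int s^2d\mu\to0$. ∎

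## References

[AL] M. Atiyah, C. LeBrun, *Curvature, cones and characteristic numbers*, Math. Proc. Cambridge Philos. Soc. 155 (2013); arXiv:1203.6389.

[Bi] O. Biquard, *Métriques d'Einstein à cusps et équations de Seiberg–Witten*, J. Reine Angew. Math. 490 (1997).

[Bo] S. Boyer, *Realization of simply-connected 4-manifolds with a given boundary*, Comment. Math. Helv. 68 (1993).

[D] L. F. Di Cerbo, *Seiberg–Witten equations on surfaces of logarithmic general type*, arXiv, December 2011.

[F] M. Freedman, *The topology of four-dimensional manifolds*, J. Differential Geom. 17 (1982).

[GS] R. Gompf, A. Stipsicz, *4-Manifolds and Kirby Calculus*, AMS, 1999.

[JMR] T. Jeffres, R. Mazzeo, Y. Rubinstein, *Kähler–Einstein metrics with edge singularities*, Ann. of Math. 183 (2016).

[KW] J. Kazdan, F. Warner, *Scalar curvature and conformal deformation of Riemannian structure*, J. Differential Geom. 10 (1975).

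[L1] C. LeBrun, *Ricci curvature, minimal volumes, and Seiberg–Witten theory*, Invent. Math. 145 (2001).

[L2] C. LeBrun, *Einstein metrics, four-manifolds, and differential topology*, Surveys in Differential Geometry VIII (2003); arXiv:math/0404359.

[L3] C. LeBrun, *Four-manifolds, curvature bounds, and convex geometry*, in Riemannian Topology and Geometric Structures on Manifolds, Birkhäuser, 2009.

[L4] C. LeBrun, *Edges, orbifolds, and Seiberg–Witten theory*, J. Math. Soc. Japan 67 (2015), 979–1021.

[LM] C. Li, C. Mantoulidis, *Positive scalar curvature with skeleton singularities*, Math. Ann. 374 (2019); arXiv:1708.08211.

[Lo] J. Lohkamp, *Scalar curvature and hammocks*, Math. Ann. 313 (1999).

[M] J. Morgan, *The Seiberg–Witten Equations and Applications to the Topology of Smooth Four-Manifolds*, Princeton, 1996.

[Ma] Y. Matsumoto, *Lefschetz fibrations of genus two: a topological approach*, in Topology and Teichmüller Spaces, World Scientific, 1996.

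[R] Y. Rollin, *Surfaces kählériennes de volume fini et équations de Seiberg–Witten*, Bull. Soc. Math. France 130 (2002).

[T] C. Taubes, *The Seiberg–Witten invariants and symplectic forms*, Math. Res. Lett. 1 (1994); *More constraints on symplectic forms from Seiberg–Witten invariants*, Math. Res. Lett. 2 (1995).

[W] C. T. C. Wall, *On the orthogonal groups of unimodular quadratic forms*, Math. Ann. 147 (1962).
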